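\documentclass[letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rate}{rate}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rank}{rank}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\Cc}{\mathcal C}
\newcommand{\af}{\mathfrak a}
\newcommand{\gf}{\mathfrak g}
\newcommand{\nf}{\mathfrak n}
\newcommand{\ms}{\mathsf m}
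\newcommand{\gb}{\mathbf g}
\newcommand{\sm}{\smallsetminus}
\newcommand{\Ga}{\Gamma}

\begin{document}

\title[Stationary measures determine discrete subgroups]{Stationary measures determine discrete subgroups of simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider two Zariski dense random walks on a simple real Lie group of any rank. Suppose that the first generates a discrete group and that its stationary measure on the Furstenberg boundary has less than full dimension. Under moment conditions, we show that the two stationary measures are singular unless the two groups are commensurable. The groups need not lie in a common discrete group, and the second is not assumed to be discrete. In higher rank the dimension hypothesis is automatic outside lattices, and we obtain the commensurability theorem of Kim and Zimmer for all discrete subgroups of higher rank simple groups.
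\end{abstract}

\maketitle

\section{Introduction}

Two subgroups of a group are \emph{commensurable} when their intersection has finite index in each. Susskind and Swarup \cite{SS} showed that a non-elementary geometrically finite subgroup of a Kleinian group is determined, up to commensurability, by its limit set. Kim and Zimmer removed the finiteness hypothesis by using stationary measures in place of limit sets. For Lie groups their theorem reads as follows.

\begin{theorem}[Kim--Zimmer \cite{KZ}]\label{thm:KZ}
Let $\Ga$ be a discrete subgroup of a simple Lie group of real rank one. If two non-elementary random walks on $\Ga$ with finite first moments have non-singular stationary measures, then they generate commensurable subgroups.
\end{theorem}

The proof has two geometric inputs. Negative curvature forces trajectories with the same limit to stay close to each other, and the discreteness of $\Ga$ leaves finitely many possibilities for their relative position. In this paper we do without both.

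Throughout, $G$ is a connected non-compact simple real Lie group with trivial center, $\Fc=G/P$ is its Furstenberg boundary, $o$ is a point of its symmetric space, and $|g|=\dist(o,go)$. Moments are taken with respect to $|\cdot|$. A Borel probability measure $\mu$ on $G$ is \emph{Zariski dense} if the group generated by its support is. Such a measure has a unique stationary measure $\nu$ on $\Fc$. If it has finite first moment, it also has a \emph{Lyapunov vector} in the open Weyl chamber. We set
$$
\dim\nu=\inf\{\dim_H Z:\nu(Z)>0\}.
$$

\begin{theorem}\label{thm:main}
For $i=1,2$, let $\mu_i$ be a Zariski dense probability measure on $G$ with finite first moment, $\Ga_i$ the group generated by its support, and $\nu_i$ its stationary measure. Assume
\begin{itemize}
\item $\Ga_1$ is discrete,
\item $\dim\nu_1<\dim\Fc$, and
\item $\mu_1$ has finite second moment if $\rank G\ge3$.
\end{itemize}
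If $\nu_1$ and $\nu_2$ are not singular, then $\Ga_2$ is discrete and commensurable with $\Ga_1$, and the two Lyapunov vectors are proportional.

If $\rank G=1$, the second hypothesis can be weakened to the singularity of $\nu_1$ with respect to Lebesgue measure.
\end{theorem}

Some hypothesis on $\nu_1$ is needed, since every lattice carries a random walk whose stationary measure is in the Lebesgue class \cite{Fur}. The theorem also fails for products of simple groups. Both points are discussed in Section \ref{sec:examples}.

\subsection{Higher rank} The dimension hypothesis can only fail for lattices. The following two statements therefore make no assumption on the size of the stationary measures.

\begin{corollary}\label{cor:thin}
Suppose $\rank G\ge2$ and $\mu_1,\mu_2$ satisfy the moment and Zariski density hypotheses of Theorem \ref{thm:main}. If $\Ga_1$ is discrete of infinite covolume and $\nu_1,\nu_2$ are not singular, then $\Ga_1$ and $\Ga_2$ are commensurable.
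\end{corollary}

\begin{corollary}\label{cor:KZ}
Let $\Ga<G$ be discrete, for instance $\mathsf{PSL}_d(\Z)<\mathsf{PSL}_d(\R)$. If two Zariski dense random walks on $\Ga$ with finite second moments have non-singular stationary measures, then they generate commensurable subgroups. First moments suffice if $\rank G\le2$.
\end{corollary}

The closest earlier results in higher rank are those of Kim--Zimmer \cite{KZ2} and Lee--van Limbeek--Tiozzo \cite{LVT}. They show that the stationary measure of a discrete group of infinite covolume is singular to Lebesgue measure. Corollary \ref{cor:thin} compares it with the stationary measure of every other Zariski dense walk with finite first moment.

\subsection{Fuchsian groups} B\'enard \cite{Ben26} and, for admissible walks, Kosenko--Tiozzo \cite{KT} recently proved the singularity conjecture of Kaimanovich--Le Prince \cite{KLP} for Fuchsian groups. Together with \cite[Theorem 1.1]{Ben26}, Theorem \ref{thm:main} gives the following.

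\begin{corollary}
Let $\mu_1$ be finitely supported and generate a non-elementary Fuchsian group $\Ga_1$. Let $\mu_2$ be a Zariski dense probability measure on $\mathsf{PSL}_2(\R)$ with finite first moment. Then $\nu_1\perp\nu_2$ unless $\Ga_2$ is commensurable with $\Ga_1$.
\end{corollary}

\subsection{Trajectories with the same limit} A trajectory spends most of its time near a Weyl chamber determined by its limit \cite{Ben21}. In rank one this chamber is a ray. In higher rank, two trajectories near the same chamber have room to drift apart. The main work of this paper is to show that they do not.

\begin{theorem}\label{thm:track}
Let $\mu_1,\mu_2$ satisfy the hypotheses of Theorem \ref{thm:main}, with $\nu_1,\nu_2$ not singular. Choose $\xi\in\Fc$ according to the normalized measure $\min(\nu_1,\nu_2)$. Let $(w_t)$ and $(w'_j)$ be independent trajectories of the two walks, conditioned to converge to $\xi$.

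Then the Lyapunov vectors are proportional. Moreover, for every $\delta>0$ there is $R>0$ such that for all large $T$, with probability at least $1-\delta$,
$$
\#\{1\le t\le T:\ \dist(w_to,w'_jo)\le R\text{ for some }j\}\ge(1-\delta)T.
$$
\end{theorem}

Already for $\mu_1=\mu_2$, this says that a dimension drop forces the limit flag to locate the trajectory up to bounded error.

\begin{remark}
The proof measures the mass of small boxes around $\xi$, whose shapes are indexed by the Weyl chamber. We bound the decay of this mass by a piecewise linear function $\Psi$, and show that $\Psi$ has a corner along the Lyapunov ray in every transverse direction. A path that zigzags between two distant trajectories would collect too much decay from this corner.

Several ingredients are borrowed. The entropies of Section \ref{sec:entropy} are variants of those of Ledrappier--Lessa \cite{LL}. The corner is obtained by applying the high entropy method of Einsiedler--Katok \cite{EK}, with the product lemma of \cite{EK,Lin}, to sceneries in the sense of Furstenberg and Hochman \cite{Hoc}. Fraczyk--Lee \cite{FL} used that method to study Bowen--Margulis--Sullivan measures. The passage from Theorem \ref{thm:track} to commensurability relies on the measure classification of Eskin--Lindenstrauss \cite{EsL}, which extends that of Benoist--Quint \cite{BQ11}. In rank one, only this last step requires an argument.
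\end{remark}

\subsection{Organization} Section \ref{sec:setup} fixes notation. We construct $\Psi$ in Section \ref{sec:entropy} and establish its corner in Section \ref{sec:corner}. Theorem \ref{thm:track} is proved in Section \ref{sec:track}. Theorem \ref{thm:main} and Corollaries \ref{cor:thin} and \ref{cor:KZ} are proved in Section \ref{sec:comm}. Section \ref{sec:examples} examines the hypotheses.

\section{Random walks in unipotent coordinates}\label{sec:setup}

\subsection{Roots and boxes} Let $K$ be the stabilizer of $o$, let $A=\exp\af$ be a compatible maximal split torus, and let $M$ be its centralizer in $K$. Fix a closed Weyl chamber $\af^+$ with interior $\af^{++}$. Let $N^+$ and $N=\exp\nf$ be the subgroups given by the positive and the negative roots, and put $P=MAN^+$ and $P^-=MAN$.

Let $\Sigma$ be the set of indivisible positive roots. It is a positive system of a reduced irreducible root system. For $\gamma\in\Sigma$, put $\nf_\gamma=\gf_{-\gamma}$ and $U_\gamma=\exp(\gf_{-\gamma}\oplus\gf_{-2\gamma})$. We have
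\begin{equation}\label{eq:bracket}
[\nf_\gamma,\nf_\delta]=\gf_{-\gamma-\delta}\qquad(\gamma,\delta\in\Sigma).
\end{equation}
Indeed, one of the two Cartan integers of the pair is at least $-1$, and in an $\mathfrak{sl}_2$-module the raising operator maps weight $j\ge-1$ onto weight $j+2$.

Call $S\subset\Sigma$ \emph{convex} if it contains every element of $\Sigma$ in the cone it spans. Then $V_S=\prod_{\gamma\in S}U_\gamma$ is a group normalized by $MA$. A root $\gamma\in S$ is \emph{extreme} if it spans an extreme ray of this cone. In that case $S\sm\gamma$ is convex and $V_S=V_{S\sm\gamma}\rtimes U_\gamma$. By removing extreme roots, any chain of convex sets can be refined to a \emph{full chain}, which goes from $\emptyset$ to $\Sigma$ one root at a time.

Fix a $K$-invariant Euclidean norm on $\gf$. Let $B\subset N$ be the exponential of the product of the closed unit balls of the root spaces, and put
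$$
B_v=e^vBe^{-v}\qquad(v\in\af).
$$
These \emph{boxes} are symmetric and normalized by $M$, and $B_{v+v'}\subset B_v$ for $v'\in\af^+$.

\subsection{Random walks} Let $\mu$ be Zariski dense with finite first moment, stationary measure $\nu$, and Lyapunov vector $\lambda\in\af^{++}$. See \cite{BQbook} for the standard facts used here. Let $(\Omega,\Pb)=(G^\Z,\mu^\Z)$, with coordinates $g_t$ and shift $\vartheta$. Put $w_t=g_1\cdots g_t$ and $\gb_t=(g_1,\dots,g_t)$, and let $\Pc=\sigma(g_t:t\le0)$ be the \emph{past}.

The forward limit $\xi\in G/P$ has law $\nu$ and depends only on the future. The backward limit $\eta\in G/P^-$ is $\Pc$-measurable. Both laws vanish on proper subvarieties. Choose $k\in K$, a Borel function of $\eta$, with $kP^-=\eta$. Almost surely there is a unique $x\in N$ with $\xi=kxP$. We put $f=kx$, and write $\nu_\omega$ for the law of $x$ given $\Pc$. Thus $\nu_\omega$ is just $\nu$ read in the chart $y\mapsto kyP$.

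Write $\xi_t,k_t,x_t,f_t$ for the values of these variables at $\vartheta^t\omega$. Then $k^{-1}w_tk_t\in P^-$, say $k^{-1}w_tk_t=n_te^{a_t}m_t$, and
\begin{equation}\label{eq:cocycle}
x=n_t\,(e^{a_t}m_t)\,x_t\,(e^{a_t}m_t)^{-1},\qquad w_tf_t=fe^{a_t}m_t.
\end{equation}
The variables $n_t,a_t,m_t$ depend only on the past and on $\gb_t$. The sequence $a_t$ is an integrable additive cocycle of mean $\lambda$. Up to sign, it is the Iwasawa cocycle of $w_t^{-1}$ at $\eta$.

For $v\in\af$ and $\gamma\in\Sigma$, put
$$
v_\gamma=\gamma(v)/\gamma(\lambda),\qquad \chi_\gamma=(\dim\gf_\gamma+2\dim\gf_{2\gamma})\,\gamma(\lambda),\qquad \chi_S=\sum_{\gamma\in S}\chi_\gamma,
$$
and $\chi=\chi_\Sigma$. The Haar measure of $V_S\cap B_{t\lambda}$ is proportional to $e^{-t\chi_S}$.

\subsection{Rates} For a Radon measure $\rho$ on $Q=V_S$, a point $y\in Q$ and $v\in\af^{++}$, define
$$
\rate_\rho(y;v)=\liminf_{T\to\infty}-\frac1T\log\rho(yB_{Tv}),\qquad \rate_\rho(y)=\rate_\rho(y;\lambda).
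$$

\begin{lemma}\label{lem:cover}
For finite measures $\rho,\kappa$ on $Q$, $v\in\af$ and $s\ge0$,
$$
\int\frac{\rho(yB_v)}{\kappa(yB_{v+s\lambda})}\,d\kappa(y)\le Ce^{\chi s}\rho(Q),
$$
where $C$ is independent of $\rho,\kappa,v,s$. Hence, for Radon measures $\rho,\kappa$ and $v\in\af^{++}$, we have $\rate_\rho(y;v)\ge\rate_\kappa(y;v)$ for $\kappa$-a.e.\ $y$.
\end{lemma}

\begin{proof}
The set $y'B_v$ is covered by $Ce^{\chi s}$ sets $Z$ with $Z^{-1}Z\subset B_{v+s\lambda}$. The integral of $\kappa(yB_{v+s\lambda})^{-1}$ over each $Z$ against $\kappa$ is at most one. Now integrate in $y'$ against $\rho$ and use Fubini. The second claim follows from Markov's inequality and the Borel--Cantelli lemma.
\end{proof}

Boxes can also be viewed in $\Fc$. Suppose $f'=fe^cmn^+$ with $c\in\af$, $m\in M$ and $n^+\in N^+$. Since $e^{-v}n^+e^v\to\id$ as $\min_\gamma\gamma(v)\to\infty$, for all $v$ deep enough in $\af^+$ we have
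\begin{equation}\label{eq:charts}
fB_{c+v+\lambda}P\subset f'B_vP\subset fB_{c+v-\lambda}P.
\end{equation}
So the rate of a measure on $\Fc$ at $fP$, computed with the sets $fB_{Tv}P$, depends only on the point $fP$. This rate is $G$-equivariant, and Lemma \ref{lem:cover} applies to it in charts.

\section{Entropy along unipotent subgroups}\label{sec:entropy}

In this section and the next, $\mu$ is also assumed to be supported on a discrete subgroup. Its Shannon entropy $H(\mu)$ is then finite.

Call a $\sigma$-algebra $\Zc\supset\Pc$ \emph{adapted} if $\Zc\vee\sigma(g_1)=\vartheta^{-1}\Zc$ modulo null sets. The chain rule and the ergodic theorem then give
\begin{equation}\label{eq:SMB}
-\tfrac1t\log\Pb(\gb_t\mid\Zc)\longrightarrow H(g_1\mid\Zc)\quad\text{a.s.}
\end{equation}
By \eqref{eq:cocycle}, $\Yc_S=\Pc\vee\sigma(xV_S)$ is adapted for every convex $S$. Put
$$
H_S=H(g_1\mid\Yc_S),\qquad h(S)=H_S-H_\emptyset,\qquad h=h(\Sigma).
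$$
Then $h(S)$ increases with $S$, and $H_\Sigma=H(\mu)$. For $v\in\af$, let $S_s(v)=\{\gamma\in\Sigma:v_\gamma\le s\}$ and
$$
\Psi(v)=\int_\R\big(h\,\mathbf 1_{s>0}-h(S_s(v))\big)\,ds.
$$
This function is Lipschitz and positively homogeneous, and it satisfies
\begin{equation}\label{eq:shift}
\Psi(v+s\lambda)=\Psi(v)+sh.
\end{equation}

\begin{theorem}\label{thm:lower}
For every $v\in\af^{++}$, we have $\rate_{\nu_\omega}(x;v)\ge\Psi(v)$ almost surely.
\end{theorem}

We also need a statement about conditional measures. Let $S$ be convex. Let $S'=\emptyset$ and $Q=V_S$, or let $S'=S\sm\gamma$ and $Q=U_\gamma$ with $\gamma$ extreme. Let $\pi:V_S\to Q$ be the projection with kernel $V_{S'}$. Suppose $\Zc$ is adapted and $\Yc_S\subset\Zc\subset\Yc_{S'}$. Let $\tau_\omega$ be the law of $\pi(x^{-1}x')$, where $x=x(\omega)$ and $x'$ is sampled from the conditional law of $x$ given $\Zc$.

\begin{proposition}\label{prop:fiber}
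Put $d=H(g_1\mid\Zc)-H_{S'}$.
\begin{enumerate}
\item Almost surely $\rate_{\tau_\omega}(\id)=d$. Equivalently, almost surely $\tau_\omega$ has rate $d$ at $\tau_\omega$-a.e.\ point.
\item For each $\epsilon>0$, with probability tending to one as $t\to\infty$, uniformly in $v\in\af$,
$$
-\log\tau_\omega(B_{a_t+v})\le-\log\tau_{\vartheta^t\omega}(B_v)+t(d+\epsilon).
$$
\end{enumerate}
\end{proposition}

Both lower bounds come from counting words. For $x^*\in N$, define $x_j^*$ by replacing $x,x_j$ with $x^*,x_j^*$ in the first equation of \eqref{eq:cocycle} at time $j$. It depends only on $x^*$, the past and $\gb_j$.

\begin{lemma}\label{lem:count}
For $\epsilon>0$ there are $r>0$ and functions $c_S\ge0$ on $\Omega$, with $\Eb\, c_S\le H_S+\epsilon$, such that the following holds. Fix a past, a point $x^*\in N$, convex sets $S_0,\dots,S_{t-1}$, and $L>0$. At most $e^L$ words $\gb_t$ occur among those $\omega$ with this past for which
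$$
x_j^*\in x_jB_{r\lambda}V_{S_j}\quad(0\le j<t)\qquad\text{and}\qquad\sum_{j<t}c_{S_j}(\vartheta^j\omega)\le L.
$$
\end{lemma}

\begin{proof}
Choose a finite partition of $N/V_S$, with boundaries null for the law of $xV_S$, such that the entropy of $g_1$ given the past and the cell of $xV_S$ is less than $H_S+\epsilon/2$. For a small $\delta>0$ and a point $y$ in a given cell, let
$$
q_S(g\mid\text{past},y)=(1-\delta)\,\Pb(g_1=g\mid\text{past},\text{cell})+\delta\mu(g).
$$
On null cells use $\mu(g)$. Let $c_S$ be the supremum of $-\log q_S(g_1\mid\text{past},y)$ over $y\in xB_{r\lambda}V_S$. It is bounded by the integrable function $-\log(\delta\mu(g_1))$. By dominated convergence, $\Eb\, c_S\le H_S+\epsilon$ for large $r$.

The product $\prod_{j<t}q_{S_j}(g_{j+1}\mid(g_i)_{i\le j},x_j^*V_{S_j})$ is a probability measure on words of length $t$. It gives mass at least $e^{-L}$ to each word being counted.
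\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $t=\lceil T\max_\gamma v_\gamma\rceil$. For $j<t$, take $S_j=\Sigma$ if $j/T$ is within $\epsilon$ of some $v_\gamma$, and $S_j=S_{j/T}(v)$ otherwise. Almost surely the following hold for all large $T$, with $C$ independent of $\epsilon$:
\begin{itemize}
\item $\delta(Tv-a_j)\ge\frac12\epsilon T\delta(\lambda)$ for all $j<t$ and $\delta\in\Sigma\sm S_j$;
\item $\sum_{j<t}c_{S_j}(\vartheta^j\omega)\le\sum_{j<t}H_{S_j}+C\epsilon T$;
\item $\Pb(\gb_t)\le e^{-tH(\mu)+\epsilon T}$.
\end{itemize}
Let $\kappa\le\nu_\omega$ be the law of $x$, given the past, restricted to the event that they hold for all $T\ge T_0$.

If $x\in x^*B_{Tv}$, then $x_j^*\in x_jB_{Tv-a_j}$. The decomposition $N=V_{\Sigma\sm S_j}V_{S_j}$ is $A$-equivariant. So for large $T$ the first condition gives $B_{Tv-a_j}\subset B_{r\lambda}V_{S_j}$. By Lemma \ref{lem:count}, for every $x^*$,
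$$
\kappa(x^*B_{Tv})\le\exp\Big(-\sum_{j<t}(H(\mu)-H_{S_j})+(C+1)\epsilon T\Big)\le e^{-T\Psi(v)+C'\epsilon T}.
$$
By Lemma \ref{lem:cover}, $\nu_\omega$ has rate at least $\Psi(v)-C'\epsilon$ at $\kappa$-a.e.\ point. Let $T_0\to\infty$ and then $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fiber}]
For the lower bound in (1), repeat the last proof conditionally on $\Zc$. Take $S_j=S'$ for $j<(1-\epsilon)t$ and $S_j=\Sigma$ afterwards. If $\pi(x^{-1}x^*)\in B_{t\lambda}$, then $x_j^*\in x_jB_{t\lambda-a_j}V_{S'}$. So at most $e^{t(H_{S'}+C\epsilon)}$ typical words are compatible with this condition. By \eqref{eq:SMB}, each has conditional probability at most $e^{-t(H(g_1\mid\Zc)-\epsilon)}$.

For (2), let $\rho$ and $\rho_t$ be the laws of $y=xV_{S'}$ given $\Zc$ and given $\Zc\vee\sigma(\gb_t)$. They live on $xV_S/V_{S'}$, on which $Q$ acts simply transitively on the right. By Bayes' formula and \eqref{eq:SMB},
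$$
\frac{d\rho_t}{d\rho}(y)=\frac{\Pb(\gb_t\mid\Yc_{S'})}{\Pb(\gb_t\mid\Zc)}=e^{td+o(t)}.
$$
Let $\kappa$ be the restriction of $\rho_t$ to the set where this density is at most $e^{t(d+\epsilon/2)}$. Apply Lemma \ref{lem:cover} to $\rho_t$ and $\kappa$. With probability tending to one,
$$
\rho(yB_{a_t+v})\ge e^{-t(d+\epsilon/2)}\kappa(yB_{a_t+v})\ge e^{-t(d+\epsilon)}\rho_t(yB_{a_t+v}).
$$
The last measure equals $\tau_{\vartheta^t\omega}(B_v)$ by \eqref{eq:cocycle}. This proves (2). Taking $v=0$ and passing to a subsequence gives the upper bound in (1).
\end{proof}

For $\gamma$ extreme in $S$, write $\tau^{S,\gamma}_\omega$ for the measure on $U_\gamma$ obtained with $\Zc=\Yc_S$. Its rate is
$$
d(S,\gamma):=h(S)-h(S\sm\gamma).
$$
Call $(S,\gamma)$ \emph{spanning} if almost surely the projection of $\supp\tau_\omega^{S,\gamma}$ to $\nf_\gamma$ spans $\nf_\gamma$.

\begin{lemma}\label{lem:span}
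Let $\gamma$ be extreme in the convex set $S$.
\begin{enumerate}
\item If $\gamma\in S_0\subset S$ with $S_0$ convex, then $d(S_0,\gamma)\le d(S,\gamma)$.
\item If $d(S,\gamma)=\chi_\gamma$, then $(S,\gamma)$ is spanning.
\item If $\gamma$ is simple and $d(S,\gamma)=d(\Sigma,\gamma)$, then $(S,\gamma)$ is spanning.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply Lemma \ref{lem:cover} to the laws of $xV_{S\sm\gamma}$ given $\Yc_S$ and given the finer $\sigma$-algebra $\Yc_{S_0}$.

(2) Otherwise, with positive probability, $\tau_\omega^{S,\gamma}$ lives on a subgroup $\exp(W\oplus\gf_{-2\gamma})$ with $W\ne\nf_\gamma$. The Haar measure of this subgroup has rate less than $\chi_\gamma$, which contradicts Lemma \ref{lem:cover}.

(3) Let $p:N\to\nf_\gamma$ be the natural homomorphism, and let $W(\omega)$ be the span in the definition. Conditioning further on $g_1$ can only shrink supports, so $m_1W(\vartheta\omega)\subset W(\omega)$. By stationarity equality holds, and by ergodicity $\dim W$ is constant.

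We claim that $W$ is $\Pc$-measurable. Approximate $W$ in probability by a function $W'$ of the coordinates $g_i$ with $i\le t$. We have $W(\omega)=m_t(\vartheta^{-t}\omega)^{-1}W(\vartheta^{-t}\omega)$, and $M$ acts isometrically on the Grassmannian. So $W$ is equally well approximated by the $\Pc$-measurable function $m_t(\vartheta^{-t}\omega)^{-1}W'(\vartheta^{-t}\omega)$. This proves the claim.

It follows that $\Zc=\Pc\vee\sigma(p(x)\bmod W)$ is adapted. It is contained in both $\Yc_S$ and $\Yc_{\Sigma\sm\gamma}$. The argument for (1), with Proposition \ref{prop:fiber}, gives
$$
d(S,\gamma)\le H(g_1\mid\Zc)-H_{\Sigma\sm\gamma}.
$$
The hypothesis therefore forces $H(g_1\mid\Zc)=H(\mu)$. Then $\Zc$ is independent of every $\gb_t$, so $p(x)\bmod W$ is determined by the past. Since $\nu$ vanishes on proper subvarieties, $W=\nf_\gamma$.
\end{proof}

\section{The corner along the Lyapunov ray}\label{sec:corner}

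We keep the assumptions of Section \ref{sec:entropy}. We also suppose that $\rank G\ge2$, and that $\mu$ has finite second moment if $\rank G\ge3$.

\begin{theorem}\label{thm:corner}
If $\dim\nu<\dim\Fc$, then there is $c_0>0$ such that
$$
\Psi(b)+\Psi(-b)\ge c_0\dist(b,\R\lambda)\qquad\text{for all }b\in\af.
$$
\end{theorem}

Fix $b\notin\R\lambda$. Partition $\Sigma$ into \emph{classes} according to the value of $b_\gamma$, and write $[\gamma]$ for the class of $\gamma$. Classes are convex, and the simple roots do not all lie in one class.

An \emph{admissible order} on $\Sigma$ is obtained as follows. Order the classes by $b_\gamma$. For each class separately, choose $c\in\af$ such that the numbers $c_\gamma$ are distinct on that class, and order the class by $c_\gamma$. The initial segments $S_\gamma=\{\delta:\delta\preceq\gamma\}$ form a full chain of convex sets. In particular
\begin{equation}\label{eq:sum}
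\sum_{\gamma\in\Sigma}d(S_\gamma,\gamma)=h.
\end{equation}

\begin{proposition}\label{prop:HE}
Fix an admissible order, and suppose $\gamma=\gamma_1+\gamma_2$ with $\gamma,\gamma_1,\gamma_2\in\Sigma$. If $(S_{\gamma_1},\gamma_1)$ and $(S_{\gamma_2},\gamma_2)$ are spanning, then $d(S_\gamma,\gamma)=\chi_\gamma$.
\end{proposition}

We postpone the proof of the proposition to Section \ref{sec:HE}.

\begin{proof}[Proof of Theorem \ref{thm:corner}]
The function $\Psi(b)+\Psi(-b)$ is continuous, homogeneous and invariant under translation by $\lambda$. So it suffices to assume that it is $\le0$ at some $b\notin\R\lambda$, and to deduce that $\dim\nu=\dim\Fc$.

\emph{Step 1: the classes do not interact.} By the definition of $\Psi$,
$$
\Psi(b)+\Psi(-b)=\int_\R\big(h-h(S_s(b))-h(\Sigma\sm S_s(b))\big)\,ds.
$$
Fix $s$ and a full chain $S_j=S_{j-1}\cup\{\gamma_j\}$. Let $L_j$ be whichever of $S_s(b)$ and its complement contains $\gamma_j$. By telescoping, the integrand equals
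$$
\sum_j\big(d(S_j,\gamma_j)-d(S_j\cap L_j,\gamma_j)\big).
$$
Each term is non-negative by Lemma \ref{lem:span}(1), so all terms vanish, for every $s$ and every chain. Use this for $s=b_\gamma$ and for $s$ slightly smaller. We obtain
\begin{equation}\label{eq:additive}
d(S,\gamma)=d(S\cap[\gamma],\gamma)\quad\text{whenever $\gamma$ is extreme in $S$.}
\end{equation}

\emph{Step 2: mixed roots are saturated.} Call a root \emph{pure} if the simple roots in its support lie in one class, which is then its own class. Call it \emph{mixed} otherwise. A root that is the sum of two roots from different classes is mixed, and lies in a third class.

We claim that every mixed root is the sum of two roots from different classes, each of which is simple or mixed. We use the following consequence of the Jacobi identity in the split Lie algebra of type $\Sigma$. If $\delta_1,\delta_2,\delta_3$, $\delta_1+\delta_2$ and $\delta_1+\delta_2+\delta_3$ lie in $\Sigma$, then so does $\delta_1+\delta_3$ or $\delta_2+\delta_3$.

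Let $\gamma$ be mixed. We first find some decomposition with summands in different classes, by induction on the height. Write $\gamma=\alpha+\delta$ with $\alpha$ simple and $\delta\in\Sigma$. If $[\alpha]=[\delta]$, then $\delta$ is mixed. By induction $\delta=\delta_1+\delta_2$, with both summands outside $[\delta]=[\gamma]$. After possibly exchanging them, $\gamma=(\alpha+\delta_1)+\delta_2$ is such a decomposition.

Now let $\gamma=\gamma_1+\gamma_2$ be such a decomposition, with $\gamma_1$ pure and not simple. Write $\gamma_1=\delta_1+\delta_2$, so that both summands are pure and in $[\gamma_1]$. After possibly exchanging them, $\gamma=\delta_1+(\delta_2+\gamma_2)$. The second summand is mixed, and the first is pure, outside $[\gamma]$, and of smaller height than $\gamma_1$. Iterating proves the claim.

Next we show, by induction on the height, that
\begin{equation}\label{eq:saturated}
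d(S_\gamma,\gamma)=\chi_\gamma\quad\text{for every mixed $\gamma$ and every admissible order.}
\end{equation}
Write $\gamma=\gamma_1+\gamma_2$ as in the claim. The three classes are distinct, so we may reorder $[\gamma_1]$ and $[\gamma_2]$ without changing $S_\gamma$. If $\gamma_i$ is simple, make it last in its class by taking $c$ close to the corresponding fundamental coweight. Then $d(S_{\gamma_i},\gamma_i)=d(\Sigma,\gamma_i)$ by \eqref{eq:additive}, so $(S_{\gamma_i},\gamma_i)$ is spanning by Lemma \ref{lem:span}(3). If $\gamma_i$ is mixed, the pair is spanning by induction and Lemma \ref{lem:span}(2). Proposition \ref{prop:HE} now gives \eqref{eq:saturated}.

Let $\theta\in\Sigma$ be proportional to the highest root. It has full support, so it is mixed. Let $J$ be the set of mixed roots in $[\theta]$. Choose $c$ with $\alpha(c)=0$ for the simple roots $\alpha\in[\theta]$ and $\alpha(c)<0$ for the other simple roots. A small perturbation of $c$ orders $[\theta]$ with $J$ as an initial segment. By \eqref{eq:additive} and \eqref{eq:saturated},
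$$
h(J)=\chi_J.
$$

\emph{Step 3: varying the past.} Apply Proposition \ref{prop:fiber} with $S=J$, $S'=\emptyset$ and $\Zc=\Yc_J$. The conditional measures of $\nu_\omega$ on the cosets of $V_J$ have rate $\chi_J$ almost everywhere. Put $p=\dim V_J$ and fix $\epsilon>0$. Cover a Euclidean ball of radius $r$ by boxes of diameter at most $r$. This shows that each conditional measure is an increasing limit of restrictions that give mass $O(r^{p-\epsilon})$ to all balls of radius $r$.

For each $\eta$, the sets $kyV_JP$ with $y\in N$ foliate the open cell opposite to $\eta$. Let $D=\dim\Fc$. Choose $\xi^0$ with law $\nu$, and independent copies $\eta^1,\dots,\eta^D$ of $\eta$. Obtain $\xi^i$ from $\xi^{i-1}$ by resampling according to the conditional measure of $\nu$ on the leaf of the $i$-th foliation. Explicitly, $\xi^{i-1}=k(\eta^i)yP$ is replaced by $\xi^i=k(\eta^i)yu_iP$, with $u_i\in V_J$. Each $\xi^i$ has law $\nu$.

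Condition on $\xi^0,\eta^1,\dots,\eta^D$. Multiplying the bounds above shows that the law of $(u_1,\dots,u_D)$ vanishes on all sets of Hausdorff dimension less than $Dp$. The map $(u_1,\dots,u_D)\mapsto\xi^D$ is rational. The image of its differential at the identity is the sum of the tangent spaces at $\xi^0$ of the $D$ foliations.

Identify $T_{\xi^0}\Fc$ with $\gf/\operatorname{Lie}P$. As $\eta$ varies, these tangent spaces are the images of $\Ad(n)\operatorname{Lie}V_J$ for $n\in N^+$. Together they span, because $\operatorname{Lie}V_J$ contains the lowest root space and $\gf$ is simple. The law of $\eta$ vanishes on proper subvarieties, so $D$ independent choices span almost surely. The map is therefore a submersion off a proper subvariety.

Consequently the preimage of a set of dimension less than $D$ has dimension less than $Dp$, and is null. Since $\xi^D$ has law $\nu$, we conclude that $\dim\nu=D$.
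\end{proof}

\subsection{Proof of Proposition \ref{prop:HE}}\label{sec:HE}
We zoom into $\nu_\omega$ along boxes that are far from the trajectory. This produces an $A$-invariant measure, whose leafwise measures we compare with the measures $\tau^{S,\gamma}$. Rescale $b$ so that $|b_\gamma|\le1/2$ for all $\gamma$.

\medskip
\emph{Step 1: an $A$-invariant measure.} The group $NA$ acts on $N$ by $(ne^a)\cdot y=ne^aye^{-a}$. The polynomial isomorphism $y\mapsto\Ad(y)\lambda$ from $N$ to $\lambda+\nf$ makes this action linear. Let $\overline N\supset N$ be the projective space of $\R\lambda\oplus\nf$. Put $\varphi(y)=\|\Ad(y)\lambda\|^{-q}$, with $q$ so large that $\varphi\le Ce^{-2\chi s}$ outside $B_{-s\lambda}$ for all $s\ge0$.

We identify a Radon measure $\sigma$ on $N$ with $0<\int\varphi\,d\sigma<\infty$, taken up to scale, with the probability measure proportional to $\varphi\sigma$. The ratio $\varphi(p\cdot y)/\varphi(y)$ extends to a positive continuous function on $NA\times\overline N$. So the right action $\sigma\mapsto(p^{-1})_*\sigma$ extends continuously to $\operatorname{Prob}(\overline N)$. Fix a cocompact lattice $\Lambda<G$ and let
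$$
X=\Lambda\backslash G\times\operatorname{Prob}(\overline N).
$$
This is a compact metrizable $NA$-space. The first factor only serves to make the $N$-action free. For $z=(\Lambda g,\kappa)$, let $\sigma_z=\varphi^{-1}\kappa|_N$.

Independently of $\omega$, choose $s$ uniformly in $[T,2T]$ and $u$ uniformly in the ball of radius $T^{1/4}$ in $\af$. Put
$$
a=Tb+s\lambda+u,\qquad z=(\Lambda,\nu_\omega)\cdot xe^a.
$$
Thus $\sigma_z(B_v)$ is proportional to $\nu_\omega(xB_{a+v})$. Let $\ms$ be a limit of the laws of $z$ as $T\to\infty$. We pass to further subsequences below without comment. The average over $u$ makes $\ms$ invariant under $A$.

By Lemma \ref{lem:cover}, for $r\ge0$ the expectations of $\sigma_z(B_{-r\lambda})/\sigma_z(B)$ and of $\sigma_z(B)/\sigma_z(B_{r\lambda})$ are at most $Ce^{\chi r}$, uniformly in $T$. Hence for $\ms$-a.e.\ $z$ we have $\int\varphi\,d\sigma_z=1$ and $\id\in\supp\sigma_z$.

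\medskip
\emph{Step 2: leafwise measures.} Let $\sigma_z^V$ be the leafwise measures of $\ms$ for $V=V_S$; see \cite[\S6]{EL}. They are defined up to scale. On a conull set they have the following properties:
\begin{itemize}
\item $\id\in\supp\sigma_z^V$, and $\sigma^V_{zv}\propto v^{-1}\sigma_z^V$ when $v\in V$ and both $z$ and $zv$ lie in this set;
\item for each fixed $v\in\af$, $\sigma^V_{ze^v}\propto e^{-v}\sigma_z^Ve^v$ almost everywhere;
\item for $V'<V$, the conditional measures of $\sigma_z^V$ on the cosets $vV'$ are the measures $v\sigma_{zv}^{V'}$.
\end{itemize}

We check that $\sigma_z^N\propto\sigma_z$. Let $c(z,n)=\int\varphi(n^{-1}y)\,d\sigma_z(y)$, which extends continuously to $X\times N$. Then $\sigma_{zn}=c(z,n)^{-1}n^{-1}\sigma_z$. For finite $T$, exchanging two independent $\nu_\omega$-distributed points gives
$$
\Eb\int F(z,n)\,d\sigma_z(n)=\Eb\int F(zn,n^{-1})\,c(z,n)^{-1}\,d\sigma_z(n).
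$$
This identity passes to $\ms$ for $F\in C_c(X\times N)$, and then holds for all Borel $F\ge0$. Consider a countably generated $\sigma$-algebra whose atoms are bounded plaques $zO_z$, with $O_z$ a neighborhood of $\id$ in $N$. Take $F(z,n)=\psi(zn)\mathbf 1_{O_z}(n)/\sigma_z(O_z)$. The identity says that averaging $\psi$ over each atom against $\sigma_z$ preserves $\int\psi\,d\ms$. This characterizes the leafwise measures.

\medskip
\emph{Step 3: the high entropy argument.} This step follows \cite{EK,Lin}. If $\delta$ is extreme in $S$, then
\begin{equation}\label{eq:product}
\sigma_z^{V_S}\propto\sigma_z^{V_{S\sm\delta}}\,\sigma_z^{U_\delta},
\end{equation}
where the right side is the image of the product measure under multiplication.

To see this, choose $v\in\ker\delta$ that is negative on $S\sm\delta$. The function $z\mapsto\sigma_z^{U_\delta}$ is $e^v$-invariant, and the $V_{S\sm\delta}$-orbits lie in stable sets of $e^v$. By the Hopf argument, on a conull set this function is constant along those orbits. Hence $\sigma_z^{V_S}=\sigma'_z\,\sigma_z^{U_\delta}$ for some measure $\sigma_z'$ on $V_{S\sm\delta}$. Disintegrating along the cosets of this normal subgroup gives $\sigma'_{zn}\propto\sigma_{zn}^{V_{S\sm\delta}}$ for $\sigma_z^{V_S}$-a.e.\ $n$. So the same holds at $\ms$-a.e.\ point, which is \eqref{eq:product}.

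Let $\gamma=\gamma_1+\gamma_2$ be as in the proposition. We claim that for $\ms$-a.e.\ $z$:
\begin{equation}\label{eq:Haar}
\begin{gathered}
\text{if the projection of $\supp\sigma_z^{U_{\gamma_i}}$ spans $\nf_{\gamma_i}$ for $i=1,2$,}\\
\text{then $\sigma_z^{U_\gamma}$ is a Haar measure.}
\end{gathered}
\end{equation}
Let $S$ consist of the roots in the cone spanned by $\gamma_1,\gamma_2$, and put $V=V_{S\sm\{\gamma_1,\gamma_2\}}$. By \eqref{eq:product},
$$
\sigma_z^V\sigma_z^{U_{\gamma_1}}\sigma_z^{U_{\gamma_2}}=c\,\sigma_z^V\sigma_z^{U_{\gamma_2}}\sigma_z^{U_{\gamma_1}}
$$
for some $c>0$. Disintegrate over $V_S/V=U_{\gamma_1}\times U_{\gamma_2}$. We get $\sigma_z^Vu_1u_2=c\,\sigma_z^Vu_2u_1$ for almost every $(u_1,u_2)$, and by continuity for all $u_i\in\supp\sigma_z^{U_{\gamma_i}}$. Taking $u_1=u_2=\id$ gives $c=1$. So the commutators of such $u_1,u_2$ lie in the closed group $R_z=\{v\in V:\sigma_z^Vv=\sigma_z^V\}$.

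We have $R_{ze^v}=e^{-v}R_ze^v$. The distance from $\id$ to the other components of $R_z$ tends to infinity along the forward $e^\lambda$-orbit of $z$. By Poincar\'e recurrence, $R_z$ is connected. For generic $v\in\af$, the subspaces $\Ad(e^{-jv})\operatorname{Lie}R_z$ converge to a sum of subspaces of root spaces. By recurrence again, $\operatorname{Lie}R_z$ is itself such a sum.

The $\nf_\gamma$-component of $\log[u_1,u_2]$ is the bracket of the projections of $u_1$ and $u_2$. Under the hypothesis of \eqref{eq:Haar}, equation \eqref{eq:bracket} therefore gives $\nf_\gamma\subset\operatorname{Lie}R_z$, and then $U_\gamma\subset R_z$. So the conditional measures of $\sigma_z^V$ on the cosets of $U_\gamma$ are Haar measures. This proves \eqref{eq:Haar}.

\medskip
\emph{Step 4: an upper bound.} Let $r_\delta(z)$ be the rate of $\sigma_z^{U_\delta}$ at $\id$. We show that
\begin{equation}\label{eq:upper}
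\int\sum_{\delta\in\Sigma}r_\delta(z)\,d\ms(z)\le h.
\end{equation}
Put $I(v)=-\log\nu_\omega(xB_v)\ge0$ and fix $n\ge1$. Averaging over $s$ telescopes, so with $v=T(b+\lambda)+u$,
$$
\Eb\big[I(a+n\lambda)-I(a)\big]\le\frac nT\,\Eb\big[I(v+(T+n)\lambda)-I(v)\big].
$$
Apply Proposition \ref{prop:fiber}(2) with $S=\Sigma$, $S'=\emptyset$, $\Zc=\Pc$ and $t=\lceil(1+\epsilon)T\rceil$. With probability tending to one,
$$
I(v+(T+n)\lambda)-I(v)\le I(v)\circ\vartheta^t-I(v)+t(h+\epsilon).
$$
The same proposition shows that $I(v)\le CT$ with probability tending to one. So we may truncate $I(v)$ and $I(v)\circ\vartheta^t$ at $CT$, after which their expectations cancel. The left side divided by $T$ is uniformly integrable, by Lemma \ref{lem:cover}. Hence
$$
\limsup_{T\to\infty}\Eb\big[I(a+n\lambda)-I(a)\big]\le nh.
$$
By lower semicontinuity, $\int\log^+\big(\sigma_z(\operatorname{int}B)/\sigma_z(B_{n\lambda})\big)\,d\ms\le nh$. Fatou's lemma gives $\int\rate_{\sigma_z}(\id)\,d\ms\le h$. Finally, \eqref{eq:product} along a full chain gives $\rate_{\sigma_z}(\id)\ge\sum_\delta r_\delta(z)$. This proves \eqref{eq:upper}.

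\medskip
\emph{Step 5: the order of the crossing times.} For $\delta\in\Sigma$, let $t_\delta$ be the first $t\ge0$ with $\delta(a_t)\ge\delta(a)$. Order $\Sigma$ by these times, and call this random order $\mathcal O$. We claim the following.
\begin{enumerate}
\item[(i)] With probability tending to one, $\mathcal O$ is admissible. Moreover, for all $\delta'\ne\delta$, the number $\delta'(a_{t_\delta}-a)$ exceeds $T^{1/4}$ if $\delta'\prec\delta$, and is less than $-T^{1/4}$ if $\delta'\succ\delta$.
\item[(ii)] Each admissible order has probability bounded away from zero.
\end{enumerate}
For the $i$-th class, put $T_i=\lfloor s+Tb_\delta\rfloor$, where $\delta$ is any of its roots. The law of large numbers gives $t_\delta=T_i+o(T)$. If $\rank G=2$, all classes are singletons and the claim follows.

In higher rank we use the central limit theorem of Benoist--Quint \cite[\S4]{BQclt}. For a Zariski dense measure with finite second moment and any starting flag, the centered and normalized Iwasawa cocycle converges in law to a Gaussian whose support is all of $\af$. This is the only use of the second moment. By the Markov property, for fixed $s/T$ the vectors $F^i=(a_{T_i}-T_i\lambda)/\sqrt T$ converge jointly to a Gaussian with full support.

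For each $\epsilon>0$, the ergodic theorem gives
$$
|a_{T_i+j}-a_{T_i}-j\lambda|\le\epsilon|j|+O(1)\qquad\text{for all }j,
$$
where the $O(1)$ term is tight. Hence for $\delta$ in the $i$-th class, in probability,
$$
t_\delta=T_i-\sqrt T\,F^i_\delta+o(\sqrt T).
$$
So the $i$-th class is ordered by the vector $c=-F^i$, and distinct crossing times are at least of order $\sqrt T$ apart. Both claims follow.

Pass to a joint limit of $(z,\mathcal O)$. From now on $S_\delta$ denotes an initial segment of $\mathcal O$.

\medskip
\emph{Step 6: a lower bound.} We show that almost surely, for each $\delta\in\Sigma$,
\begin{equation}\label{eq:lowerHE}
r_\delta(z)\ge d(S_\delta,\delta),
\end{equation}
and that the projection of $\supp\sigma_z^{U_\delta}$ spans $\nf_\delta$ whenever $(S_\delta,\delta)$ is spanning.

Return to finite $T$. Put $t=t_\delta$ and $S=\{\delta':\delta'(a_t-a)\ge0\}$. By (i), $S=S_\delta$ with probability tending to one. For each fixed time $j$ and fixed $\omega,u$, the variable $\delta(a_j-a)$ has density at most $1/(T\delta(\lambda))$, because $s$ is uniform. Sum over $j\le3T$. Outside an event of vanishing probability, the law of $(\vartheta^t\omega,\delta(a_t-a))$ is then bounded by a constant times the restriction of $\Pb\otimes\mathrm{Leb}$ to the set
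$$
\{(\omega,r):0\le r\le|\delta(a_1(\vartheta^{-1}\omega))|\}.
$$
This is a finite measure that does not depend on $T$. In particular the overshoot $\delta(a_t-a)$ is tight.

Let $\omega'$ be a conditionally independent copy of $\omega$, given $a$, the past, $\gb_t$ and $x_tV_S$. Let $x'$ and $z'$ be the corresponding points. Then $z'$ has the same law as $z$, and by \eqref{eq:cocycle},
$$
z=z'y,\qquad y=(e^{a_t-a}m_t)\,(x_t')^{-1}x_t\,(e^{a_t-a}m_t)^{-1}\in V_S.
$$
The variable $(x_t')^{-1}x_t$ is tight. By (i), the $V_{S\sm\delta}$-component of $y$ therefore tends to $\id$ in probability. Since $t$ is a stopping time, the law $\tau$ of the $U_\delta$-component of $y$, given $\omega'$ and $a$, is the conjugate of $\tau^{S,\delta}_{\vartheta^t\omega'}$ by $e^{a_t-a}m_t$. These conjugations form a tight family of automorphisms of $U_\delta$.

Pass to a joint limit of all these variables. We obtain $z=z'y$ with $y\in U_\delta$. Both $z$ and $z'$ have law $\ms$, and the law of $y$ given $(z',\tau,S)$ is $\tau$. By the domination above, $\tau$ is an $MA$-conjugate of a random measure whose law is absolutely continuous with respect to that of $\tau_\omega^{S,\delta}$. So $\tau$ has rate $d(S,\delta)$ at $\tau$-a.e.\ point. If $(S,\delta)$ is spanning, differences of points in the projection of $\supp\tau$ span $\nf_\delta$.

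Since $z$ and $z'$ are both typical, $\sigma_z^{U_\delta}\propto y^{-1}\sigma_{z'}^{U_\delta}$. Lemma \ref{lem:cover}, applied to $\sigma_{z'}^{U_\delta}$ and $\tau$, gives \eqref{eq:lowerHE}. Also $y\in\supp\sigma_{z'}^{U_\delta}$ almost surely, so $\supp\tau\subset\supp\sigma_{z'}^{U_\delta}$. This gives the statement about spans.

\medskip
\emph{Conclusion.} By \eqref{eq:sum} and \eqref{eq:upper}, equality holds almost surely in \eqref{eq:lowerHE}. By (ii), $\mathcal O$ equals the given order with positive probability. On that event, Step 6 and \eqref{eq:Haar} show that $\sigma_z^{U_\gamma}$ is a Haar measure. Therefore $d(S_\gamma,\gamma)=r_\gamma(z)=\chi_\gamma$. \qed

\section{Random walks track each other}\label{sec:track}

We now prove Theorem \ref{thm:track}. Unprimed symbols refer to $\mu_1$ and primed symbols to $\mu_2$. The function $\Psi$ is that of $\mu_1$. Let $\mathbf P$ be the law of the pair $(\omega,\omega')$ in the theorem. Its marginals are bounded by constant multiples of $\Pb$ and $\Pb'$.

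Since $\xi=\xi'$, we can write $f'=fe^cmn^+$ as in \eqref{eq:charts}. Put $\tilde a_j=c+a_j'$. By \eqref{eq:cocycle},
\begin{equation}\label{eq:relative}
w_t^{-1}w_j'=f_t\,m_t^{-1}\,e^{\tilde a_j-a_t}\,m\,(e^{-a'_j}n^+e^{a'_j})\,m'_j\,(f_j')^{-1}.
\end{equation}
The term in parentheses tends to $\id$. So the task is to compare the two sequences $(a_t)$ and $(\tilde a_j)$ in $\af$.

\begin{lemma}\label{lem:forward}
Let $\Cc\subset\af^{++}\cup\{0\}$ be a closed cone and let $\epsilon,\delta>0$. There is $R$ such that for every finite measure $\rho$ on $\Fc$ and every $j\ge0$, with $\Pb'$-probability at least $1-\delta$,
$$
\rho(f'B_{a_j'+v}P)\le e^{-\Psi(v)+\epsilon|v|}\,\rho(f'B_{a_j'}P)\qquad\text{for all $v\in\Cc$ with $|v|\ge R$.}
$$
The same holds for the first walk.
\end{lemma}

\begin{proof}
The last sentence is the case $\mu_2=\mu_1$. Fix $v\in\af^{++}$. Given $g_1'$, the point $\xi'$ has law $g_1'\nu_2$. So Lemma \ref{lem:cover} gives
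$$
\rate_{\nu_2}(\xi';v)\ge\rate_{g_1'\nu_2}(\xi';v)=\rate_{\nu_2}(\xi'_1;v).
$$
By ergodicity, this rate is almost surely constant. On a set of full $\nu_1$-measure, hence of positive $\nu_2$-measure, we have $\rate_{\nu_2}\ge\rate_{\nu_1}\ge\Psi(v)$ by Theorem \ref{thm:lower}. So the constant is at least $\Psi(v)$. Use a countable dense set of directions, the monotonicity of boxes and the continuity of $\Psi$. We obtain that almost surely
\begin{equation}\label{eq:uniform}
\nu'_{\omega'}(x'B_v)\le e^{-\Psi(v)+o(|v|)}\qquad\text{as $v\to\infty$ in $\Cc$.}
\end{equation}

Replacing $\rho$ by $(w_j')^{-1}\rho$ and applying the shift, we may assume that $j=0$ and that $\rho$ is a measure on $N$ depending only on the past. Let $E\subset N$ be compact. For large $v\in\Cc$ and $y\in x'B_v$, we have $yB_\lambda\subset x'B$. By Fubini and the covering argument of Lemma \ref{lem:cover},
$$
\int_E\frac{\rho(x'B_v)}{\rho(x'B)\,\nu'_{\omega'}(x'B_v)}\,d\nu'_{\omega'}(x')\le C\int_{EB}\frac{d\rho(y)}{\rho(yB_\lambda)}\le C_E.
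$$
So the probability that $x'\in E$ and the integrand exceeds $e^{\epsilon|v|/2}$ is at most $C_Ee^{-\epsilon|v|/2}$. Sum over the points $v$ of a lattice in $\af$ that lie in a slightly larger cone. Then interpolate by monotonicity and apply \eqref{eq:uniform}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:track}]
Normalize $|\lambda|=1$, and call $\langle v,\lambda\rangle$ the \emph{level} of $v\in\af$. Put $I(v)=-\log\nu_1(fB_{v-\lambda}P)$. Fix $\epsilon>0$ and a closed cone $\Cc$ as above. Constants $C$ and $O(\cdot)$ will not depend on $\epsilon$.

By Lemma \ref{lem:forward} with $\rho=\nu_1$ and by \eqref{eq:charts}, the points $p=a_t$ and, for large $j$, the points $p=\tilde a_j$ each satisfy
\begin{equation}\label{eq:forward}
I(p+v)\ge I(p)+\Psi(v)-\epsilon|v|\qquad(v\in\Cc,\ |v|\ge R)
\end{equation}
with probability as close to one as we wish, once $R$ is large. By \eqref{eq:uniform} for the first walk and Proposition \ref{prop:fiber}(2), with probability tending to one as $T\to\infty$,
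\begin{equation}\label{eq:global}
I(v)\ge\Psi(v)-\epsilon T\quad(v\in\Cc,\ |v|\le CT),\qquad I(s\lambda)\le sh+\epsilon T\quad(0\le s\le CT).
\end{equation}

\emph{The Lyapunov vectors.} Choose $n$ with $n\lambda-\lambda'\in\af^{++}$, and take $\Cc$ to contain this vector, $\lambda$ and $\lambda'$ in its interior. Apply \eqref{eq:forward} at $p=\tilde a_T$. With \eqref{eq:global} and \eqref{eq:shift}, this gives
$$
nTh+\epsilon T\ge I(nT\lambda)\ge T\big(\Psi(\lambda')+\Psi(-\lambda')+nh\big)-C\epsilon T.
$$
Since $\epsilon$ is arbitrary, Theorem \ref{thm:corner} shows that $\lambda'$ is a positive multiple of $\lambda$.

\emph{Good levels.} Call a time $t$ \emph{good} for the first walk if \eqref{eq:forward} holds at $a_t$, if $f_t$ lies in a fixed large compact set, and if
$$
|a_{t+i}-a_t-i\lambda|\le\epsilon|i|+R_0\qquad\text{for all }i\in\Z.
$$
Define good times for the second walk in the same way. For $s\ge\epsilon T$, let $p(s)$ and $q(s)$ be the last points of $(a_t)$ and $(\tilde a_j)$ before their levels first exceed $s$. Call $s$ a \emph{good level} if both corresponding times are good.

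The other levels in $[\epsilon T,2T]$ are crossed by steps taken at bad times, and the steps are uniformly integrable. So we can choose the compact set, $R_0$ and $R\ge R_0/\epsilon$ such that, for large $T$ and with probability at least $1-\epsilon$, all levels in $[0,2T]$ are good outside a set of measure $2\epsilon T$. We work on this event, intersected with \eqref{eq:global}.

For good levels $s<s'$,
\begin{equation}\label{eq:straight}
p(s')-p(s)=(s'-s)\lambda+O(\epsilon(s'-s)+R_0),
\end{equation}
and the same holds for $q$. Put $J(s)=I(p(s))-sh$. Then \eqref{eq:global} and \eqref{eq:forward} give, for good levels in $[0,2T]$,
\begin{equation}\label{eq:J}
|J(s)|\le C\epsilon T,\qquad J(s')\ge J(s)-C\epsilon(s'-s)\quad\text{if }s'-s\ge R.
\end{equation}

\emph{The zigzag.} Call $s\in[0,T]$ \emph{very good} if it is good and, in every interval $[s,s+r]\subset[0,2T]$, a proportion at least $7/8$ of the levels are good. By the Hardy--Littlewood maximal inequality, the remaining levels in $[0,T]$ have measure at most $C\epsilon T$. Let $\mathcal D$ be the set of very good $s$ with $|p(s)-q(s)|\ge R$. We claim that
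\begin{equation}\label{eq:far}
\operatorname{Leb}(\mathcal D)\le C\epsilon T.
\end{equation}

Let $s\in\mathcal D$, and put $b=q(s)-p(s)$ and $L=|b|$. The level of $b$ is $O(R_0)$, so $\dist(b,\R\lambda)\ge L/2$. Also $L=o(T)$ uniformly in $s$, since $\lambda'$ is proportional to $\lambda$. Fix $n\ge1$, depending only on $\Cc$, such that the ball of radius $2$ about $n\lambda$ lies in $\Cc$. There are good levels
$$
s'\in[s+nL,\,s+2nL]\qquad\text{and}\qquad s''\in[s+3nL,\,s+4nL].
$$
By \eqref{eq:straight},
\begin{align*}
q(s')-p(s)&=b+(s'-s)\lambda+O(\epsilon L),\\
p(s'')-q(s')&=-b+(s''-s')\lambda+O(\epsilon L).
\end{align*}
Apply \eqref{eq:forward} at $p(s)$ and then at $q(s')$. For small $\epsilon$, Theorem \ref{thm:corner} gives
$$
J(s'')-J(s)\ge\Psi(b)+\Psi(-b)-O(\epsilon L)\ge c_0L/4.
$$

Now choose $s_1\in\mathcal D$ within distance one of $\inf\mathcal D$. Inductively, choose $s_{i+1}\in\mathcal D\cap[s_i''+R,T]$ within distance one of the infimum of that set, until it is empty. The intervals $[s_i-1,s_i''+R]$ cover $\mathcal D$, so $\operatorname{Leb}(\mathcal D)\le6n\sum_iL_i$. Add the gains over the intervals $[s_i,s_i'']$, and use \eqref{eq:J} on the gaps and at the two ends. This gives $\frac{c_0}4\sum_iL_i\le C\epsilon T$, which proves \eqref{eq:far}.

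So outside a set of measure $C\epsilon T$, every level $s\in[0,T]$ is good and satisfies $|p(s)-q(s)|<R$. Call such levels \emph{close}. In rank one the same conclusion is immediate, because a point of $\af$ is determined by its level. In that case \eqref{eq:forward} and Theorem \ref{thm:corner} are not needed.

\emph{From levels to times.} Given $\delta$, the ergodic theorem provides $n_0$ and a compact subset of $G$ with the following property. The times $t$ for which $f_t$ lies in this set, and the level of $a_{t+i}-a_t$ exceeds one for all $i\ge n_0$, have density at least $1-\delta/2$. At most $n_0$ such times have level in any given unit interval. At most $C\epsilon T$ of the unit intervals $[i,i+1]\subset[0,T]$ contain no close level. Choose $\epsilon$ much smaller than $\delta/n_0$.

Then, with probability at least $1-\delta$, there are $(1-\delta)T$ such times $t\le T$ for which the level of $a_t$ is within one of a close level $s$. Since $p(s)$ comes from a good time, $|a_t-p(s)|$ is bounded in terms of $R_0$. So $a_t$ is within bounded distance of $q(s)=\tilde a_j$, where $j$ is good. By \eqref{eq:relative}, $w_t^{-1}w'_j$ is bounded.
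\end{proof}

\section{Non-singular stationary measures}\label{sec:comm}

We use the following case of the main classification result of \cite{EsL}.

\begin{theorem}[Eskin--Lindenstrauss {\cite[Theorem 1.3]{EsL}}]\label{thm:EL}
Let $\Lambda<G$ be discrete, and let $\mu$ be a Zariski dense probability measure on $G$ with finite first moment. Every ergodic $\mu$-stationary probability measure on $\Lambda\backslash G$ is either $G$-invariant or carried by a finite orbit of the group generated by $\supp\mu$.
\end{theorem}

For lattices, a stronger form of the next lemma is due to B\'enard--de Saxc\'e \cite{BdS}.

\begin{lemma}\label{lem:limit}
In this setting, suppose the orbit of $y\in\Lambda\backslash G$ is infinite. Then every vague limit $\ms$ of the measures $\frac1T\sum_{t=1}^T\Eb\,\delta_{yw_t}$ is a multiple, possibly zero, of Haar measure.
\end{lemma}

Granting the lemma, we finish the proof of the main theorem.

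\begin{proof}[Proof of Theorem \ref{thm:main}]
The absolutely continuous part of a stationary measure on $\Fc$ is stationary. By uniqueness, each $\nu_i$ is therefore either absolutely continuous or singular with respect to Lebesgue measure. The hypotheses make $\nu_1$ singular, and hence $\nu_2$ as well. The Lyapunov vectors are proportional by Theorem \ref{thm:track}.

Apply that theorem with $\delta=1/4$ to obtain $R$. Since the drift is positive, there is $n_0$ such that most times $t$ satisfy $|w_t^{-1}w_{t+i}|>2R$ for all $i\ge n_0$. Pass to an $n_0$-separated set of such times. We find $c,C>0$ such that for large $T$, with probability at least $1/2$, there are $cT$ pairs $(t,j)$ with
$$
t\le T,\qquad j\le CT,\qquad|w_t^{-1}w_j'|\le R,
$$
no two of which share a coordinate.

Choose a compact Lebesgue-null set $Z\subset\Fc$ with $\nu_1(Z)$ and $\nu_2(Z)$ close enough to one. By the ergodic theorem, with probability at least $1/3$, at least $cT/2$ of these pairs also satisfy $\xi_t\in Z$ and $\xi_j'\in Z$. For such a pair, $g=w_t^{-1}w_j'$ satisfies $\Ga_1w_j'=\Ga_1g$ and $g\xi_j'=\xi_t$. So $(\Ga_1w_j',\xi_j')$ lies in the compact set
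$$
E=\{(\Ga_1g,\zeta):|g|\le R,\ g\zeta\in Z\}\subset\Ga_1\backslash G\times\Fc.
$$
By Fubini, $E$ is null for the product of Haar measure and $\nu_2$.

Under $\Pb'$, the point $\xi'_j$ has law $\nu_2$ and is independent of $w_j'$. Hence some vague limit $\ms$ of the measures $\frac1T\sum_{j\le T}\Eb\,\delta_{\Ga_1w_j'}$ satisfies $(\ms\otimes\nu_2)(E)>0$. Thus $\ms$ is not a multiple of Haar measure. By Lemma \ref{lem:limit}, the $\Ga_2$-orbit of the base point of $\Ga_1\backslash G$ is finite. In other words, $\Ga_1\cap\Ga_2$ has finite index in $\Ga_2$. In particular $\Ga_2$ is discrete.

We can now use the same pairs to study the first walk on $\Ga_2\backslash G$, since $\Ga_2w_t=\Ga_2g^{-1}$ and $g^{-1}\xi_t\in Z$. The same argument shows that $\Ga_1\cap\Ga_2$ has finite index in $\Ga_1$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:limit}}
The measure $\ms$ is finite and stationary. There are only countably many finite orbits. Indeed, fix a finitely generated Zariski dense subgroup of $\langle\supp\mu\rangle$. If $\Lambda g$ has finite orbit, then conjugation by $g$ maps a finite index subgroup of it into $\Lambda$. There are countably many such homomorphisms, and each determines $g$. By Theorem \ref{thm:EL}, it remains to show that $\ms(Y)=0$ for each finite orbit $Y$.

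Put $F(z)=\log^+(1/\dist(z,Y))$, using a metric induced by a left-invariant metric on $G$. Since $Y$ is invariant, $|F(zw_n)-F(z)|\le C|w_n|$ for $z\notin Y$. The adjoint representation is strongly irreducible with positive top exponent. So there is $n$ with $\Eb\log\|\Ad(w_n^{-1})v\|\ge2$ for all unit vectors $v\in\gf$ \cite{BQbook}. By dominated convergence, $\Eb F(zw_n)\le F(z)-1$ whenever $F(z)$ is large.

Put $\beta(r)=\Eb(C|w_n|-r)^+$, which tends to zero as $r\to\infty$. For large $L$ and all $z\notin Y$,
$$
\Eb(F(zw_n)-L)^+-(F(z)-L)^+\le-\mathbf 1_{F(z)\ge L}+\beta(|F(z)-L|).
$$
Average this inequality along the walk from $y$, which never meets $Y$. The left side telescopes, and $F$ vanishes outside a compact set. We get
$$
\ms(Y)\le\beta(L)+\int_{(\Lambda\backslash G)\sm Y}\beta(|F-L|)\,d\ms.
$$
The right side tends to zero as $L\to\infty$. \qed

\subsection{Proof of Corollaries \ref{cor:thin} and \ref{cor:KZ}}
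For Corollary \ref{cor:thin} we must check that $\dim\nu_1<D=\dim\Fc$. Quint \cite{Qui} proved that the growth indicator of a Zariski dense discrete subgroup of infinite covolume in a higher rank simple group is strictly smaller, on $\af^{++}$, than the sum of the positive roots counted with multiplicity. At $\lambda$ this sum equals $\chi$. So there is $c>0$ such that, with probability tending to one, $w_t$ belongs to a fixed set of at most $e^{t(\chi-c)}$ elements.

Condition on the past. By \eqref{eq:cocycle}, with probability tending to one, $x$ lies in one of $e^{t(\chi-c)}$ translates of $B_{(1-\epsilon)t\lambda}$. Put $r=e^{-Ct}$ with $C$ large. Inside a fixed compact set, each translate is covered by $O(e^{-(1-\epsilon)t\chi}r^{-D})$ balls of radius $r$. For small $\epsilon$ this makes $O(r^{-D}e^{-ct/2})$ balls in total. The Borel--Cantelli lemma along a subsequence gives $\dim\nu_1<D$.

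In rank one, Corollary \ref{cor:KZ} is Theorem \ref{thm:KZ}. In higher rank, if one of the two subgroups has infinite covolume, apply Corollary \ref{cor:thin}. Otherwise both are lattices, and so both have finite index in $\Ga$. \qed

\section{Necessity of the hypotheses}\label{sec:examples}

\subsection{Dimension and moments} Every cocompact lattice in $G$ carries a generating measure with finite exponential moment whose stationary measure is in the Lebesgue class \cite{Fur,BL}. Two non-commensurable lattices thus give equivalent stationary measures. On the other hand, every lattice in $\mathsf{SL}_d(\R)$ also carries finitely supported generating measures with $\dim\nu<\dim\Fc$ \cite{KLP}, and Theorem \ref{thm:main} applies to those.

Some moment condition on $\mu_2$ is needed as well. By \cite[Proposition 6.1]{KZ}, a finitely supported symmetric walk on a group that surjects onto $\Z$ shares its stationary measure with a walk on the kernel. We do not know whether the second moment can be replaced by the first when $\rank G\ge3$. Nor do we know whether, in higher rank, the dimension hypothesis can be replaced by singularity.

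\subsection{An example: products of Schottky groups} Theorem \ref{thm:main} and Corollary \ref{cor:KZ} fail for semisimple groups, even for finitely supported walks.

\begin{proposition}
A discrete subgroup of $\mathsf{PSL}_2(\R)\times\mathsf{PSL}_2(\R)$ carries two finitely supported Zariski dense random walks that have the same stationary measure, of less than full dimension, and that generate non-commensurable groups.
\end{proposition}

\begin{proof}
Let $a,b$ freely generate a Schottky group $\Ga<\mathsf{PSL}_2(\R)$. Let $\mu$ be the uniform measure on $\{a,b\}$, with stationary measure $\nu$. Then $\dim\nu<1$. The measures $\mu_1=\mu\otimes\mu$ and $\mu_2=\mu\otimes\mu^{*2}$ on $\Ga\times\Ga$ both have stationary measure $\nu\otimes\nu$, which is carried by a set of dimension less than two. Each group $\Ga_i$ has Zariski dense projections to both factors and contains $(a^{-1}b,\id)$. So each is Zariski dense.

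Let $\phi:\Ga\to\Z$ send $a$ and $b$ to $1$. Every $(g,g')\in\Ga_i$ satisfies $\phi(g')=i\,\phi(g)$. Hence $\phi(g)=0$ on $\Ga_1\cap\Ga_2$, and this subgroup has infinite index in both groups.
\end{proof}

\end{document}
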